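\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\up}{\boldsymbol{\upsilon}}
\newcommand{\la}{\lambda}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfS}{\mathbf S}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Qv}{\mathbb Q(\up)}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
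\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\bb}{\mathsf b}
\newcommand{\dn}{\mathsf d}
\newcommand{\mg}{\mathsf m}
\newcommand{\spl}{\mathsf s}
\newcommand{\uu}{\mathsf u}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\qi}[1]{[\![#1]\!]}
\newcommand{\qb}[2]{\left[\!\!\left[\genfrac{}{}{0pt}{}{#1}{#2}\right]\!\!\right]}

\begin{document}

\title[A categorification of $\bfU(\mathfrak{gl}_{m|n})$]{A categorification of the quantum supergroup $\bfU(\mathfrak{gl}_{m|n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

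\begin{abstract}
For all $m$ and $n$, we construct a monoidal triangulated category of equivariant coherent sheaves whose Grothendieck ring over $\Qv$ is the entire quantum enveloping superalgebra $\bfU(\mathfrak{gl}_{m|n})$. We also categorify the finite and the affine quantum Schur superalgebras by convolution on a super analogue of the Steinberg variety.
\end{abstract}

\maketitle

A geometric realisation of an algebra derives its defining relations from the geometry of some spaces, and a categorification lifts these relations to isomorphisms or exact triangles. For quantum $\mathfrak{gl}_n$, both are available. Beilinson, Lusztig and MacPherson \cite{BLM} realised it on pairs of partial flags, and Ginzburg and Vasserot \cite{GV} obtained the affine version from the equivariant $K$-theory of Steinberg varieties. Categorifications of the entire algebra were given by Khovanov and Lauda \cite{KL} and Rouquier \cite{Ro}. The corresponding actions on coherent sheaves were found by Cautis, Kamnitzer and Licata \cite{CKL} and Cautis and Kamnitzer \cite{CK}.

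Much less is known for $\mathfrak{gl}_{m|n}$. Du and Gu \cite{DG} proved the algebraic part of the theorem in \cite{BLM}, by embedding $\bfU(\mathfrak{gl}_{m|n})$ in the product of the quantum Schur superalgebras $\bfS(m|n,r)$. They had to replace the geometry by computations in Hecke algebras. Khovanov \cite{Kh} categorified the positive half of quantum $\mathfrak{gl}_{1|2}$, and Khovanov and Sussan \cite{KS} that of quantum $\mathfrak{gl}_{m|1}$. For $\mathfrak{gl}_{1|1}$, the entire algebra or its tensor representations have been categorified by Tian \cite{Ti}, Sartori \cite{Sa}, and Ellis, Petkova and V\'ertesi \cite{EPV}. Related geometry for general $m,n$ appears in \cite{VV,RR,OR}. Most recently, Yang \cite{Y} gave a Lagrangian construction of the non-quantised enveloping and Schur superalgebras. As far as we know, there has been no convolution realisation of the quantum Schur superalgebras, and no categorification of the entire quantum supergroup for general $m,n$. This paper gives both.

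To a weight $\la\in\mathbb N^{m+n}$ we attach the variety $X_\la$ of pairs $(F,x)$, where $F$ is a flag of type $\la$ and $x$ is an endomorphism which preserves $F$ and vanishes on its first $m$ subquotients. Kernels on the fibre products of the $X_\la$ form a monoidal triangulated category under convolution. Let $\cU$ be the subcategory generated by the Hecke correspondences and some explicit shifts of the identity. The main result, Theorem \ref{main}, is that the Grothendieck ring of $\cU$ over $\Qv$ is $\bfU(\mathfrak{gl}_{m|n})$. In each degree $r$, the category of all kernels categorifies the affine quantum Schur superalgebra, and an explicit thick subcategory categorifies $\bfS(m|n,r)$ (Theorem \ref{schur}).

The construction has three ingredients. The first is the family of varieties $X_\la$. They mix the cotangent bundles used in \cite{GV,CKL} with the Grothendieck resolutions used in \cite{CK}, and such fibre products were studied by Douglass and R\"ohrle \cite{DoR}. The second is that a flag correspondence defines a kernel of either kind through its complex of differential forms. These complexes go back to Carrell and Lieberman \cite{CL} and Tanisaki \cite{Ta}; compare also \cite{AMSS}. We use them to turn the blow-up formula for Hodge cohomology into exact triangles of kernels, uniformly in the weight. The third is the idea, taken from the green--red webs of Tubbenhauer, Vaz and Wedrich \cite{TVW}, that the even and odd parts interact through a single relation on two strands. Here that relation comes from one divisor in $T^*\PP^1\times\PP^1$.

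The paper is arranged as follows. The algebras are recalled in \S1, and the convolution categories are set up in \S2. Kernels are attached to flag correspondences in \S3, and the key triangles are proved in \S4. The Schur superalgebras are treated in \S5. In \S6 we derive the defining relations of $\bfU(\mathfrak{gl}_{m|n})$ from the key triangles, and \S7 contains the main theorem.

We do not obtain everything that is known for $\mathfrak{gl}_n$. The category $\cU$ is defined geometrically, and we give no presentation of its morphisms. Like the algebra in \cite{DG}, it lies in a product over all degrees. Its counterparts in each degree are idempotent complete with finite dimensional $\Hom$ spaces, but we make no such claim for $\cU$ itself. We do not treat the idempotented form at non-polynomial weights, and we determine the integral Grothendieck ring of $\cU$ only modulo torsion.

We fix positive integers $m,n$ and an indeterminate $\up$, and put
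$$\cZ=\mathbb Z[\up,\up^{-1}],\qquad z_0=\up^2,\qquad z_1=z=\up^{-2}.$$
For $1\le i\le m+n$, let $\hat i=0$ if $i\le m$ and $\hat i=1$ otherwise, and let $\up_i=\up^{(-1)^{\hat i}}$. Thus $\up_i^2=z_{\hat i}$. We write $\qi a=1+t+\dots+t^{a-1}$ and $\qb ba$ for the Gaussian polynomials in $\mathbb N[t]$. All schemes are over $\CC$, and all functors and fibre products are derived.

\section{Preliminaries}

\begin{definition}[\cite{Z}, {\cite[\S7]{DG}}]\label{defU}
The $\Qv$-algebra $\bfU=\bfU(\mathfrak{gl}_{m|n})$ has generators $K_i^{\pm1}$ $(1\le i\le m+n)$ and $E_h,F_h$ $(1\le h<m+n)$. With $Y$ standing for $E$ or for $F$, the relations are:
\begin{itemize}
\item[(QS1)] $K_iK_i^{-1}=1$ and $K_iK_j=K_jK_i$;
\item[(QS2)] $K_iE_h=\up_i^{\delta_{i,h}-\delta_{i,h+1}}E_hK_i$ and $K_iF_h=\up_i^{\delta_{i,h+1}-\delta_{i,h}}F_hK_i$;
\item[(QS3)] $E_hF_k-(-1)^{\delta_{h,m}\delta_{k,m}}F_kE_h=\delta_{h,k}\dfrac{K_hK_{h+1}^{-1}-K_h^{-1}K_{h+1}}{\up_h-\up_h^{-1}}$;
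\item[(QS4)] $Y_hY_k=Y_kY_h$ for $|h-k|>1$;
\item[(QS5)] $Y_h^2Y_k+Y_kY_h^2=(\up+\up^{-1})Y_hY_kY_h$ for $|h-k|=1$ and $h\ne m$;
\item[(QS6)] $Y_m^2=0$ and, if $m,n\ge2$,
\begin{multline*}
Y_mY_{m-1}Y_mY_{m+1}+Y_{m+1}Y_mY_{m-1}Y_m+Y_mY_{m+1}Y_mY_{m-1}\\
+Y_{m-1}Y_mY_{m+1}Y_m=(\up+\up^{-1})Y_mY_{m-1}Y_{m+1}Y_m.
\end{multline*}
\end{itemize}
\end{definition}
The last relation is the super commutator relation of \cite[(QS6)]{DG}, expanded by means of (QS4) and $Y_m^2=0$.

Let $\bfH$ be the Hecke algebra of $\mathfrak S_r$ over $\Qv$, with $(T_i-\up^2)(T_i+1)=0$. Let $\widehat\bfH\supset\bfH$ be the extended affine Hecke algebra of $GL_r$. Let $\Lambda(m|n,r)$ be the set of $\la\in\mathbb N^{m+n}$ with sum $r$. The parabolic subalgebra $\bfH_\la$ has a one dimensional representation in which $T_i$ acts by $\up^2$ within the first $m$ parts of $\la$ and by $-1$ within the last $n$ parts. Let $\varepsilon_\la\in\bfH_\la$ be the corresponding idempotent. The tensor superspace $V(m|n)^{\otimes r}$ is isomorphic to $\bigoplus_\la\varepsilon_\la\bfH$ as an $\bfH$-module. The \emph{quantum Schur superalgebra} \cite{DR} and its affine version are
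$$\bfS(m|n,r)=\bigoplus_{\la,\mu\in\Lambda(m|n,r)}\varepsilon_\la\bfH\varepsilon_\mu,\qquad
\widehat\bfS(m|n,r)=\bigoplus_{\la,\mu\in\Lambda(m|n,r)}\varepsilon_\la\widehat\bfH\varepsilon_\mu .$$
Let $I_r$ be the ideal of $\bfU$ generated by the elements
$$K_1\cdots K_mK_{m+1}^{-1}\cdots K_{m+n}^{-1}-\up^r,\qquad (K_i-1)(K_i-\up_i)\cdots(K_i-\up_i^r).$$

\begin{lemma}\label{known}
\begin{enumerate}
\item We have $\bfU/I_r\cong\bfS(m|n,r)$ and $\bigcap_{r\ge0}I_r=0$.
\item Let $W=\bigoplus_{\la\in\Lambda(m|n,r)}W_\la$ be a $\bfU$-module. Suppose that $K_i$ acts on $W_\la$ by $\up_i^{\la_i}$ and that $\dim W_\la=r!/\prod_i\la_i!$. Then $W\cong V(m|n)^{\otimes r}$, and its annihilator is $I_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The isomorphism in (1) is the presentation of El Turkey and Kujawa \cite{TK}. The homomorphism $\bfU\to\prod_r\bfS(m|n,r)$ of Du and Gu kills $\bigcap_rI_r$, and it is injective by \cite[\S9]{DG}.

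In (2), $W$ is a module for the semisimple algebra $\bfU/I_r$, and it has the same character as the faithful module $V(m|n)^{\otimes r}$. The simple modules have distinct highest weights, so their characters are linearly independent.
\end{proof}

All our sheaves are equivariant for $\TT=\CC^\times\times\{\pm1\}$, where the second factor acts trivially on every space. Let $\langle k\rangle$ be the twist by the character $t\mapsto t^k$ of $\CC^\times$, and let $\Pi$ be the twist by the sign character. A \emph{shift} is any composite of $[\pm1]$, $\langle\pm1\rangle$ and $\Pi$. An object is \emph{built from} given objects if it lies in the smallest strictly full triangulated subcategory containing all their shifts.

For a triangulated category $\mathcal A$ stable under shifts, $K(\mathcal A)$ denotes its Grothendieck group modulo the usual super relation $[\Pi M]=-[M]$. It is a $\cZ$-module with $\up[M]=[M\langle1\rangle]$, and we put $\bfK(\mathcal A)=K(\mathcal A)\otimes_\cZ\Qv$. We need the shifts
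$$\sigma_0=\Pi[-1]\langle1\rangle,\qquad\sigma_1=\langle-1\rangle,\qquad\{j\}_e=\sigma_e^{2j}\quad(e=0,1).$$
They multiply classes by $\up$, $\up^{-1}$ and $z_e^j$, respectively. For $f=\sum f_jt^j\in\mathbb N[t]$, let $f\cdot_eM=\bigoplus_jM\{j\}_e^{\oplus f_j}$. We omit $e$ when it is clear.

\section{Some convolution categories}

A \emph{coloured composition} $\mu=(\mu_1,\dots,\mu_k)$ of $r$ is a composition in which each part $\mu_i$ has a colour $e_i\in\{0,1\}$. We also write it as a word in the letters $\sx_a$ (a part $a$ of colour $0$) and $\sy_a$ (a part $a$ of colour $1$). Zero parts may be omitted. A part equal to $1$ is called \emph{thin}. We regard $\la\in\Lambda(m|n,r)$ as a coloured composition by giving $\la_i$ the colour $\hat i$.

Let $V=\CC^r$, $G=GL(V)$ and $\fg=\End V$, and let $t\in\CC^\times$ act on $\fg$ by $t^2$. Let $\Fl_\mu$ be the variety of flags $0=F_0\subset F_1\subset\dots\subset F_k=V$ with $\dim F_i/F_{i-1}=\mu_i$. Put
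$$X_\mu=\{(F,x)\in\Fl_\mu\times\fg\mid xF_i\subset F_{i-1+e_i}\text{ for all }i\}.$$
This is a vector bundle over $\Fl_\mu$, and it is proper over $\fg$. If all colours are $0$, it is $T^*\Fl_\mu$. If all colours are $1$, it is the partial Grothendieck resolution. Let
$$\cC(\mu,\nu)=D^b\Coh^{G\times\TT}(X_\mu\times_\fg X_\nu)$$
be the category of \emph{kernels from $\nu$ to $\mu$}. It is idempotent complete. Its $\Hom$ spaces are finite dimensional, because $\CC^\times$ contracts $\fg$.

Since the $X_\nu$ are smooth and proper over $\fg$, the convolution $MN=p_{13*}(p_{12}^*M\otimes p_{23}^*N)$ is an associative functor $\cC(\mu,\nu)\times\cC(\nu,\kappa)\to\cC(\mu,\kappa)$, exact in each variable; see \cite{BR,BNP}. The unit $\one=\one_\mu$ is the structure sheaf of the diagonal. Any kernel whose definition involves a negative part is understood to be zero.

Let $Y\to X_\mu\times_\fg X_\nu$ be a proper equivariant map from a quasi-smooth derived scheme, and let $\mathcal L$ be a shifted line bundle on $Y$. We write $[Y,\mathcal L]$ for the direct image of $\mathcal L$. Base change gives
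\begin{equation}\label{span}
[Y,\mathcal L]\,[Y',\mathcal L']\cong[Y\times_{X_\nu}Y',\mathcal L\otimes\mathcal L'].
\end{equation}

Kernels can also be placed side by side.

\begin{lemma}\label{juxt}
There are associative functors
$$\boxtimes:\cC(\mu,\nu)\times\cC(\mu',\nu')\longrightarrow\cC(\mu\mu',\nu\nu'),$$
exact in each variable, with $\one\boxtimes\one\cong\one$ and $(MN)\boxtimes(M'N')\cong(M\boxtimes M')(N\boxtimes N')$.
\end{lemma}
\begin{proof}
We work $\TT$-equivariantly with the stacks $\mathfrak M_r=\fg/G$ and $\mathfrak X_\mu=X_\mu/G$. Let $\mathfrak M_{r,s}$ be the stack of $(r+s)$-dimensional spaces with an endomorphism and an invariant $r$-dimensional subspace. It is smooth over $\mathfrak M_r\times\mathfrak M_s$ and proper over $\mathfrak M_{r+s}$, and
$$\mathfrak X_{\mu\mu'}=(\mathfrak X_\mu\times\mathfrak X_{\mu'})\times_{\mathfrak M_r\times\mathfrak M_s}\mathfrak M_{r,s}.$$
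Define $M\boxtimes M'$ by pulling the external product back to $\mathfrak X_{\mu\mu'}\times_{\mathfrak M_{r,s}}\mathfrak X_{\nu\nu'}$ and pushing it forward to $\mathfrak X_{\mu\mu'}\times_{\mathfrak M_{r+s}}\mathfrak X_{\nu\nu'}$. By base change, each of these three steps preserves units and convolution. The two triple products agree, since both are obtained in the same way from the stack with two nested invariant subspaces.
\end{proof}

We say that $\one\boxtimes M\boxtimes\one$ \emph{applies} $M$ to the parts in the middle. By Lemma \ref{juxt}, kernels applied to disjoint sets of parts commute.

The colour of a thin part can be changed. Indeed, $X_{\sx_1}$ is the origin of $X_{\sy_1}=\mathbb A^1$, and its structure sheaf defines kernels
$$\uu\in\cC(\sy_1,\sx_1),\qquad\dn\in\cC(\sx_1,\sy_1).$$

\section{Two realisations of flag correspondences}

In this section all parts have the same colour $e$. A \emph{correspondence} from $\nu$ to $\mu$ is a smooth projective $G$-variety $C$ with an equivariant map to $\Fl_\mu\times\Fl_\nu$. Both projections are smooth, because flag varieties are homogeneous. So the composite $C\circ C'=C\times_{\Fl_\nu}C'$ is again a correspondence. We attach a kernel $\Phi_e(C)\in\cC(\mu,\nu)$ to $C$. For $\xi\in\fg$, let $\iota_\xi$ denote contraction with the vector field of $\xi$ on $C$.

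\smallskip\noindent\textbf{Colour $1$.} Let $C^1\subset C\times\fg$ be the derived zero scheme of the section of $TC$ given by the action. We have $(\Fl_\mu)^1=X_\mu$ and $(\Fl_\mu\times\Fl_\nu)^1=X_\mu\times_\fg X_\nu$. Put $\Phi_1(C)=[C^1,\cO]$. This is the direct image of the Koszul complex
\begin{equation}\label{kos1}
\Big(\bigoplus_p\Omega^p_C\otimes\cO_\fg\,[p]\langle-2p\rangle,\ \iota_x\Big).
\end{equation}

\smallskip\noindent\textbf{Colour $0$.} Let $\widehat C$ be the pullback of $X_\mu\times X_\nu=T^*\Fl_\mu\times T^*\Fl_\nu$ to $C$. At a point of $\widehat C$ with covectors $x,x'$, let $\theta\in T^*C$ be the difference of their pullbacks. Let $C^0\subset\widehat C$ be the derived zero scheme of $\theta$. Since $\iota_\xi\theta=\operatorname{tr}(\xi(x-x'))$, the action map $\fg\to TC$ induces a map $C^0\to X_\mu\times_\fg X_\nu$. Let
$$w_C=\omega_C[-\dim C]\langle2\dim C\rangle,\qquad\varrho_\mu=\bigotimes_i\det(F_i/F_{i-1})^{\dim F_{i-1}},$$
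and put
$$\Phi_0(C)=\big[C^0,\ w_C\otimes w_{\Fl_\nu}^{-1}\otimes\varrho_\mu\otimes\varrho_\nu^{-1}\big].$$
The last three factors are pulled back from $\Fl_\mu\times\Fl_\nu$ and do not depend on $C$. Up to this twist, $\Phi_0(C)$ is the direct image of
\begin{equation}\label{kos0}
\Big(\bigoplus_p\Omega^p_C\otimes\cO_{\widehat C}\,[-p]\langle2p\rangle,\ \theta\wedge\Big).
\end{equation}
The Koszul algebra $\cO_{X_\mu\times X_\nu}\otimes\Lambda\fg$ of $X_\mu\times_\fg X_\nu$ acts on this complex through the contractions $\iota_\xi$.

\begin{lemma}\label{comp}
The diagonal correspondence is sent to $\one$, and $\Phi_e(C\circ C')\cong\Phi_e(C)\Phi_e(C')$.
\end{lemma}
\begin{proof}
The first assertion is immediate. For the second we use \eqref{span} and the exact sequence
$$0\longrightarrow T^*\Fl_\nu\longrightarrow T^*C\oplus T^*C'\longrightarrow T^*(C\circ C')\longrightarrow0.$$
Its dual shows that $(C\circ C')^1=C^1\times_{X_\nu}C'^1$.

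For $e=0$, let $C'$ start at $\kappa$. Then $C^0\times_{X_\nu}C'^0$ is the derived zero scheme of a section of $T^*C\oplus T^*C'$ on the pullback of $X_\mu\times X_\nu\times X_\kappa$ to $C\circ C'$. The sequence eliminates the covector in $X_\nu$ and leaves $(C\circ C')^0$, compatibly with the maps from the cotangent bundles to $\fg^*$. It also gives $w_{C\circ C'}=w_C\otimes w_{C'}\otimes w_{\Fl_\nu}^{-1}$, so the line bundles agree.
\end{proof}

The Grassmannian $\Gr=\Fl_{(a,b)}$ is a correspondence between $(a,b)$ and $(a+b)$ in either direction. Applying $\Phi_e$ gives the \emph{split} $\spl_{a,b}$, from $(a+b)$ to $(a,b)$, and the \emph{merge} $\mg_{a,b}$, from $(a,b)$ to $(a+b)$. For $e=1$ both are $[X_{(a,b)},\cO]$. For $e=0$ they live on the zero section:
\begin{equation}\label{ms0}
\spl_{a,b}=\big[\Gr,\det(F_1)^b[-ab]\langle2ab\rangle\big],\qquad\mg_{a,b}=\big[\Gr,\det(V/F_1)^{-a}\big].
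\end{equation}
On two thin parts of colour $e$ we put $\bb_e=\spl_{1,1}\mg_{1,1}$.

Suppose that $\mu'$ arises from $\mu$ by dividing one part into $(a,b)$. The correspondence $\Fl_{\mu'}$ from $\mu$ to $\mu'$ is sent to $\one\boxtimes\spl_{a,b}\boxtimes\one$, and the opposite one to $\one\boxtimes\mg_{a,b}\boxtimes\one$. Indeed, these kernels live on $X_{\mu'}$ for $e=1$ and on $\Fl_{\mu'}\times_{\Fl_\mu}X_\mu$ for $e=0$. The quotients $w_{\Fl_{\mu'}}/w_{\Fl_\mu}$ and $\varrho_{\mu'}/\varrho_\mu$ involve only the divided part, and they give the line bundles in \eqref{ms0}. By Lemma \ref{comp}, \emph{every product of merges and splits of colour $e$ is $\Phi_e$ of the composite correspondence}.

\begin{lemma}\label{bigon}
Merges are associative, splits are coassociative, and
$$\mg_{a,b}\,\spl_{a,b}\cong\qb{a+b}{a}\cdot_e\one.$$
\end{lemma}
\begin{proof}
Both ways of merging three parts $a,b,c$ come from $\Fl_{(a,b,c)}$, and likewise for splits. The product $\mg_{a,b}\spl_{a,b}$ is $\Phi_e(\Gr)$. The group $H^j(\Gr,\Omega^p)$ vanishes for $j\ne p$. For $j=p$ it is a trivial $G$-module, and the dimensions are the coefficients of the Gaussian polynomial.

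If $e=1$, filtering \eqref{kos1} by $p$ shows that $\Phi_1(\Gr)$ is a sheaf on $\fg$ with a filtration by the free modules $H^p(\Gr,\Omega^p)\otimes\cO_\fg\{p\}_1$. The filtration splits because $G\times\TT$ is reductive.

If $e=0$, then $\theta=0$, and $\Phi_0(\Gr)$ is a dg module over $\Lambda(\fg[1])$ with cohomology $\bigoplus_pH^p(\Gr,\Omega^p)\{p\}_0$. This lies in even degrees, and so does $\operatorname{Ext}^*_{\Lambda(\fg[1])}(\CC,\CC)=\operatorname{Sym}(\fg^*[-2])$. Hence the module is the direct sum of its cohomology.
\end{proof}

The next result is the source of all triangles within one colour.

\begin{proposition}\label{blowup}
Let $C$ be a correspondence and $C_0\subset C$ a smooth closed $G$-stable subvariety. Let $\widetilde C$ be the blow-up of $C$ along $C_0$, with exceptional divisor $D$. There is an exact triangle
$$\Phi_e(C)\longrightarrow\Phi_e(\widetilde C)\oplus\Phi_e(C_0)\longrightarrow\Phi_e(D)\longrightarrow.$$
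\end{proposition}
\begin{proof}
Pullback of forms along an equivariant map over $\Fl_\mu\times\Fl_\nu$ commutes with $\iota_x$, $\iota_\xi$ and $\theta\wedge$. So it acts on \eqref{kos1} and \eqref{kos0} by maps of dg modules. The blow-up square therefore gives a commutative square of kernels, and we must show that its total complex is acyclic.

This can be checked after forgetting the equivariance and the dg module structure. Filter the four complexes by $p$. Up to a shift and a twist, the $p$-th layer of the total complex is a direct image of a flat base change of the total complex of
$$\Omega^p_C\longrightarrow\pi_*\Omega^p_{\widetilde C}\oplus\pi_*\Omega^p_{C_0}\longrightarrow\pi_*\Omega^p_D,$$
where $\pi$ denotes the maps to $C$. The blow-up formula for Hodge sheaves \cite{Gr,GN} says that this sequence is an exact triangle, so each layer is acyclic.
\end{proof}

\section{The key triangles}

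The first two lemmas concern a fixed colour $e$.

\begin{lemma}\label{key1}
For $a\ge0$ there is an exact triangle
$$\spl_{a,1}\mg_{a,1}\longrightarrow(\mg_{a-1,1}\boxtimes\one)(\one\boxtimes\bb_e)(\spl_{a-1,1}\boxtimes\one)\ \oplus\ \one\longrightarrow(\mg_{a-1,1}\spl_{a-1,1})\boxtimes\one\longrightarrow.$$
Its mirror image, with the thin part on the left, also holds.
\end{lemma}
\begin{proof}
Let $\dim V=a+1$. The first term comes from the variety $C$ of pairs of hyperplanes $(H,H')$. Let $C_0$ be the diagonal. The blow-up $\widetilde C$ consists of the triples $(H,H',U)$ with $U\subset H\cap H'$ and $\dim U=a-1$, and $D$ is the locus $H=H'$. These two varieties are the composite correspondences of the two longer products in the statement. Now apply Proposition \ref{blowup}. For the mirror image, use pairs of lines.
\end{proof}

Next we perform three operations on a single part. They are either two thin splits on one side and one thin merge on the other side, or two thin merges on one side and one thin split on the other side. This can be done in three orders. For $j=0,1,2$, let $\sA_j$ be the resulting kernel when there are exactly $j$ pairs (split, merge) in which the split is performed first. Thus all merges come first in $\sA_0$, and all splits come first in $\sA_2$. Let $\sA_1^\bb$ be the composite of $\sA_1$ with $\bb_e$, applied to the two parallel thin parts.

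\begin{lemma}\label{key2}
In each of these situations there is an exact triangle
$$\sA_0\longrightarrow\sA_1^\bb\oplus\sA_2\longrightarrow\sA_2\oplus\sA_2\{1\}_e\longrightarrow.$$
\end{lemma}
\begin{proof}
Consider two splits on the left and one merge on the right of a part $a$, so that $\dim V=a+1$. Let $C$ be the variety of pairs $(P,H)$ of a plane and a hyperplane, a correspondence from $(a,1)$ to $(2,a-1)$. Let $C_0$ be the locus $P\subset H$. It is the zero scheme of a transverse section of the rank two bundle $\Hom(P,V/H)$. Hence
$$\widetilde C=\{(L,P,H)\mid L\subset P\cap H,\ \dim L=1\},\qquad D=\{(L,P,H)\mid L\subset P\subset H\}.$$
We have $\Phi_e(\widetilde C)\cong(\mg_{1,1}\boxtimes\one)\sA_1$, and $\Phi_e(D)\cong\qi2\cdot\Phi_e(C_0)$ by Lemma \ref{bigon}. Compose the triangle of Proposition \ref{blowup} with $\spl_{1,1}\boxtimes\one$. By coassociativity, $\Phi_e(C)$ becomes $\sA_0$ and $\Phi_e(C_0)$ becomes $\sA_2$.

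The other three situations follow in the same way from the correspondences obtained by dualising the flags, by exchanging source and target, or by doing both.
\end{proof}

We now compare the two colours. Put $\uu_2=\uu\boxtimes\uu$ and $\dn_2=\dn\boxtimes\dn$.

\begin{lemma}\label{key3}
\begin{enumerate}
\item Each of $\uu\dn$ and $\dn\uu$ is an extension of $\one$ and $\one[1]\langle-2\rangle$.
\item We have $\mg_{1,1}\,\dn_2\,\spl_{1,1}=0$ and $\mg_{1,1}\,\uu_2\,\spl_{1,1}=0$.
\item The kernel $\dn_2\bb_1$ has a filtration with subquotients $\dn_2$, $\bb_0\dn_2[1]\langle-2\rangle$ and $\dn_2\langle-2\rangle$. The kernel $\bb_1\uu_2$ has a filtration with subquotients $\uu_2$, $\uu_2\bb_0[1]\langle-2\rangle$ and $\uu_2\langle-2\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{span}, $\uu\dn$ is the structure sheaf of $0\in\mathbb A^1$, and $\dn\uu$ is that of $0\times_{\mathbb A^1}0$. Both are computed by the Koszul complex of the coordinate function.

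(2) Both $\uu_2$ and $\dn_2$ are the structure sheaf of the graph of the inclusion $X_{\sx_1\sx_1}=T^*\PP^1\subset X_{\sy_1\sy_1}$. By \eqref{span} and \eqref{ms0}, each product is the direct image of a shifted line bundle of degree $-1$ from $\PP^1$ to the point $X_{\sx_2}\times_\fg X_{\sy_2}$. So it is zero.

(3) By \eqref{span}, $\dn_2\bb_1$ is the structure sheaf of $X_{\sx_1\sx_1}\times_\fg X_{\sy_1\sy_1}$. Write the points of $T^*\PP^1\times\PP^1$ as $(L,x,L')$, where $x$ is given by a map $\tau:V/L\to L$. The fibre product is the zero scheme of the composite
$$L'\longrightarrow V/L\overset{\tau}{\longrightarrow}L\longrightarrow V/L'.$$
It is therefore the divisor $2\Delta+N$, where $\Delta=\{L=L'\}$ and $N=\{\tau=0\}=\PP^1\times\PP^1$. The chain of ideals $\cO\supset\cO(-\Delta)\supset\cO(-\Delta-N)\supset\cO(-2\Delta-N)$ has subquotients
$$\cO_\Delta,\qquad\cO_N(-\Delta),\qquad\cO_\Delta(-\Delta-N).$$
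Here $\cO(-\Delta)=L\otimes(V/L')^{-1}$ and $\cO(-N)=(V/L)\otimes L^{-1}\langle-2\rangle$. So the first and third subquotients are $\dn_2$ and $\dn_2\langle-2\rangle$. By \eqref{ms0}, $\bb_0\dn_2=\cO_N(-\Delta)[-1]\langle2\rangle$, which identifies the second.

The line bundle $\cO_N(-\Delta)=L\otimes L'\otimes(\det V)^{-1}$ is symmetric in $L$ and $L'$. Exchanging the two factors therefore gives the assertion for $\bb_1\uu_2$.
\end{proof}

In terms of classes, parts (1) and (3) read
\begin{equation}\label{dumb}
\begin{gathered}
{[\uu\dn]=(1-z)[\one],\qquad[\dn\uu]=(1-z)[\one],}\\
{[\dn_2\bb_1]+z[\bb_0\dn_2]=(1+z)[\dn_2],\qquad[\bb_1\uu_2]+z[\uu_2\bb_0]=(1+z)[\uu_2].}
\end{gathered}
\end{equation}

\section{Categorification of the quantum Schur superalgebras}

A \emph{word} is a convolution product of kernels $\one\boxtimes M\boxtimes\one$, where $M$ is a merge, a split, $\uu$ or $\dn$. Let $\cS(\mu,\nu)$ be the thick subcategory of $\cC(\mu,\nu)$ generated by all shifts of words. These subcategories are closed under convolution. Put
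$$\cC_r=\bigoplus_{\la,\mu\in\Lambda(m|n,r)}\cC(\la,\mu),\qquad\cS_r=\bigoplus_{\la,\mu\in\Lambda(m|n,r)}\cS(\la,\mu).$$
Both are idempotent complete monoidal triangulated categories with finite dimensional $\Hom$ spaces. We compute their Grothendieck rings by reducing to $\omega=\sy_1\cdots\sy_1$.

Let $\sB_i\in\cC(\omega,\omega)$ apply $\bb_1$ to the parts $i,i+1$, and let $\cB$ be the category of objects built from products of the $\sB_i$. Let $\sT_i$ be the fibre of the map $\sB_i\to\one$ given by restriction to the diagonal. We use the following results of Bezrukavnikov and Riche \cite{BR,Ri}. The $\sT_i$ are invertible and satisfy the braid relations, and $\sT_i^{-1}$ is a shift of the cone of a map $\one\langle-2\rangle\to\sB_i$. These are isomorphisms between sheaves supported on the fibre product, so they hold in $\cC(\omega,\omega)$.

We thus have kernels $\sT_w$ for $w\in\mathfrak S_r$, and
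\begin{equation}\label{Tw}
\sT_w\sT_i^{\pm1}\text{ is built from }\sT_w\text{ and }\sT_{ws_i}.
\end{equation}
In particular, $\cB$ is the category of objects built from the $\sT_w$. The choice of reduced expression in the next proof is suggested by the partial trace argument for Rouquier complexes; see \cite{Ho}.

\begin{lemma}\label{orth}
If $w\ne1$, there is no nonzero map from $\sT_w$ to a shift of $\one$. The graded space $\bigoplus_k\Hom(\one,\one[j]\langle k\rangle)$ vanishes for $j\neq0$, and for $j=0$ it is a polynomial ring in $r$ variables of the same nonzero degree.
\end{lemma}
\begin{proof}
Let $F$ be the standard flag for a basis $v_1,\dots,v_r$. Let $B$ be its stabiliser, with Lie algebra $\fb=\mathfrak t\oplus\mathfrak n$, and let $O\subset\Fl_\omega$ be the opposite big cell through $F$. Fixing the first flag to be $F$ identifies kernels with $B\times\TT$-equivariant sheaves on the derived zero scheme of the action in $\fb\times\Fl_\omega$. The unit becomes $\delta_*\cO_\fb$, where $\delta(x)=(x,F)$. Hence the maps from $M$ to shifts of $\one$ are computed by
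$$R\Gamma\big(B,R\Hom_{\cO(\fb)}(\delta^*M,\cO(\fb))\big).$$

Let $M_0$ be the complex of sections over $O$ of the restriction of $M$ to $x=0$. It is a dg module over $\Omega^\bullet(O)$. The complex $\delta^*M$ has a minimal graded free resolution, generated by the cohomology of $M_0\otimes_{\Omega^\bullet(O)}\CC$. Let $\chi$ be a dominant cocharacter. Its weights on $\Omega^\bullet(O)$ are $\ge0$, and its weights on $\cO(\fb)$ and $\Lambda\mathfrak n^*$ are $\le0$. It follows that there are no such maps if all weights of $\chi$ on $H^*(M_0)$ are positive. For $M=\one$ we have $M_0=\CC$. Taking $\chi$ regular, we see that only $\cO(\mathfrak t)$ contributes, and this proves the second assertion.

Let $w\ne1$, and let $k$ be the largest index with $s_k\le w$. There is a reduced factorisation $w=w's_kw''$ with $w',w''\in\mathfrak S_k$. So $\sT_w$ is built from kernels $M=M'\sT_kM''$, where $M'$ and $M''$ are products of $\sB_1,\dots,\sB_{k-1}$. Such an $M$ is the fibre of $\Phi_1(C)\to\Phi_1(C_0)$, where $C$ is the correspondence of $M'\sB_kM''$ and the divisor $C_0$ is that of $M'M''$. Let $C_O$ and $C_{0,O}$ be the preimages of $\{F\}\times O$.

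Let $\chi(t)$ multiply $v_1,\dots,v_k$ by $t$ and fix the other basis vectors. A point of $C_O$ consists of a chain of flags in $F_k$ ending with a flag $F'$, a subspace $H$ with $F'_{k-1}\subset H\subset F_{k+1}$, and a chain of flags in $H$. Since the last flag lies in $O$, the space $H$ is the graph of a map $F_k/F'_{k-1}\to\CC v_{k+1}$. Projection along $v_{k+1}$ makes $C_O$ the total space of a line bundle over $C_{0,O}$. The cocharacter $\chi$ acts trivially on the base, and with weight $1$ on linear functions on the fibres. So the kernels of $\Omega^p_{C_O}\to\Omega^p_{C_{0,O}}$ have positive weights. Their cohomology computes $H^*(M_0)$, and the first assertion follows.
\end{proof}

\begin{proposition}\label{hecke}
We have $\cS(\omega,\omega)=\cB$. There is an isomorphism $\bfH\cong\bfK(\cB)$ with $T_i\mapsto\up^2(1-[\sB_i])$.
\end{proposition}
\begin{proof}
By \eqref{Tw}, $\sT_w\sT_y^{-1}$ is built from the $\sT_{wx^{-1}}$ with $x\le y$. By Lemma \ref{orth}, there are no maps from $\sT_w$ to shifts of $\sT_y$ unless $w\le y$. So the $\sT_w$ give a semiorthogonal decomposition of $\cB$. Again by Lemma \ref{orth}, each piece is the bounded homotopy category of finitely generated $\mathbb Z\times\mathbb Z/2$-graded free modules over a polynomial ring. These pieces are idempotent complete. Hence $\cB$ is thick, and the $[\sT_w]$ form a basis of $K(\cB)$. We have $\up^2(1-[\sB_i])=-\up^2[\sT_i]$, and the quadratic relation follows from $[\sB_i]^2=(1+z)[\sB_i]$. This gives the isomorphism.

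It remains to show that every word from $\omega$ to $\omega$ lies in $\cB$. For a coloured composition $\mu$, let $\mathsf S_\mu$ split all parts into thin parts, and let $\mathsf M_\mu$ merge them back. We first claim that $\mathsf S_\mu\mathsf M_\mu$ lies in the thick subcategory generated by shifts of products of the kernels $\bb_e$. It suffices to treat one part, and we use induction on its size. Apply Lemma \ref{key1} to the middle of
$$\mathsf S_{(a+1)}\mathsf M_{(a+1)}=(\mathsf S_{(a)}\boxtimes\one)\,\spl_{a,1}\mg_{a,1}\,(\mathsf M_{(a)}\boxtimes\one).$$
Put $R=\mathsf S_{(a)}\mathsf M_{(a)}\boxtimes\one$. Two of the three resulting terms are sums of shifts of $R$. The third is a summand of $R(\one\boxtimes\bb_e)R$, by Lemma \ref{bigon} applied to the part $a-1$. This proves the claim.

Let $\sP_\mu\in\cS(\omega,\mu)$ be $\mathsf S_\mu$ followed by $\uu$ on every part of colour $0$. We show that, for every word $W$ from $\nu$ to $\mu$, the kernel $\sP_\mu W$ lies in the thick subcategory generated by $\cB\sP_\nu$. The case $\mu=\nu=\omega$ will then finish the proof. We may assume that $W$ has a single factor. If it is a split or $\uu$, then $\sP_\mu W\cong\sP_\nu$. If it is $\dn$, use Lemma \ref{key3}(1). If it is a merge, then $\mathsf S_\mu W$ is a summand of
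$$\mathsf S_\mu W\mathsf M_\nu\mathsf S_\nu\cong\mathsf S_\mu\mathsf M_\mu\mathsf S_\nu.$$
Now use the claim, and move the kernels $\uu$ past each $\bb_0$. This is possible because $\uu_2\bb_0$ is built from $\bb_1\uu_2$ and $\uu_2$, by Lemma \ref{key3}(3).
\end{proof}

\begin{theorem}\label{schur}
There are algebra isomorphisms
$$\bfK(\cS_r)\cong\bfS(m|n,r),\qquad\bfK(\cC_r)\cong\widehat\bfS(m|n,r).$$
Moreover, $K(\cC_r)$ is torsion free. So the equivariant $K$-theory of $\bigsqcup_{\la,\mu}X_\la\times_\fg X_\mu$ is a $\cZ$-form of $\widehat\bfS(m|n,r)$.
\end{theorem}
\begin{proof}
Let $\sQ_\la\in\cS(\la,\omega)$ apply $\dn$ to the thin parts which are to have colour $0$, and then apply $\mathsf M_\la$. By Lemma \ref{bigon} and \eqref{dumb}, $[\sQ_\la\sP_\la]=c_\la[\one_\la]$ with $0\ne c_\la\in\cZ$. So $\varepsilon'_\la=c_\la^{-1}[\sP_\la\sQ_\la]$ is a nonzero idempotent of $\bfK(\cB)=\bfH$. It lies in $\bfH_\la$, because it is formed separately on each part.

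If $i,i+1$ lie in a part of colour $1$, then $[\sB_i\sP_\la]=(1+z)[\sP_\la]$ by Lemma \ref{bigon}, so $T_i\varepsilon'_\la=-\varepsilon'_\la$. If they lie in a part of colour $0$, then $\sB_i\sP_\la=0$ by Lemma \ref{key3}(2), so $T_i\varepsilon'_\la=\up^2\varepsilon'_\la$. Hence $\varepsilon'_\la=\varepsilon_\la$.

The maps $[M]\mapsto c_\mu^{-1}[\sP_\la M\sQ_\mu]$ are multiplicative, and they give isomorphisms
$$\bfK(\cS(\la,\mu))\cong\varepsilon_\la\bfH\varepsilon_\mu,\qquad\bfK(\cC(\la,\mu))\cong\varepsilon_\la\bfK(\cC(\omega,\omega))\varepsilon_\mu,$$
with inverses $[N]\mapsto c_\la^{-1}[\sQ_\la N\sP_\mu]$. This proves the first isomorphism of the theorem.

Let $\omega_0=\sx_1\cdots\sx_1$. By \eqref{dumb}, the class of $\uu^{\boxtimes r}$ is invertible over $\Qv$. Conjugation by it identifies $\bfK(\cC(\omega,\omega))$ with $\bfK(\cC(\omega_0,\omega_0))$, and it takes $T_i$ to $[\bb_0]-1$, applied to the parts $i,i+1$. By the theorem of Kazhdan--Lusztig and Ginzburg \cite[Thm.~7.2.5 and \S7.6]{CG}, the second algebra is $\widehat\bfH$. Its generator $T_i$ is $-1-\up^2[\Omega_i]$, where $\Omega_i$ is the relative cotangent bundle on the $i$-th non-diagonal component of the Steinberg variety. Up to conjugation by a line bundle, this is $[\bb_0]-1$. The second isomorphism follows.

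Finally, $K(\cC(\la,\mu))$ is the $P\times\TT$-equivariant $K$-group of the fibre of $X_\la\times_\fg X_\mu$ over a point of $\Fl_\la$ with stabiliser $P$. It embeds in the $K$-group equivariant for $\TT$ and a maximal torus of $P$. The fibre is paved by vector bundles over Schubert cells, so the latter group is free over $\cZ$ by the cellular fibration lemma \cite[\S5.5]{CG}.
\end{proof}

\section{Generators and relations for the quantum supergroup}

Let $\cC=\prod_{r\ge0}\cC_r$, with componentwise triangles and convolution. We define objects of $\cC$ by saying what they do to each $\la\in\mathbb N^{m+n}$.
\begin{itemize}
\item $\cK_i^{\pm1}$ is $\sigma_{\hat i}^{\pm\la_i}\one_\la$.
\item $\cG_i^{(a)}$ is $\qb{\la_i}{a}\cdot_{\hat i}\one_\la$. By Lemma \ref{bigon}, it splits $a$ off the $i$-th part and merges it back.
\item For $h\ne m$, $\cE_h^{(a)}$ splits $a$ off the left of the part $h+1$ and merges it into the part $h$. Likewise, $\cF_h^{(a)}$ splits $a$ off the right of the part $h$ and merges it into the part $h+1$.
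\item $\cE_m^{(1)}$ and $\cF_m^{(1)}$ are defined in the same way, with $\dn$ and $\uu$, respectively, applied to the moving thin part.
\end{itemize}
We omit the superscript $(1)$.

\begin{definition}
Let $\cU\subset\cC$ be the monoidal triangulated category of all objects built from convolution products of the objects above.
\end{definition}

Write $k_i,g_i,e_h,f_h$ for the classes of $\cK_i,\cG_i,\cE_h,\cF_h$ in $\bfK(\cU)$. A relation in $\bfK(\cU)$ cannot be checked weight by weight. It must come from finitely many triangles, each valid for all weights at once and with all terms in $\cU$.

We obtain these as follows. Apply a triangle of \S4 to given parts of every $\la$, and compose it on both sides with words of a fixed shape. The result is a triangle in $\cC$. If all its terms but one lie in $\cU$, counting direct summands separately, then so does the remaining one. We then have a relation in $K(\cU)$. The filtrations of Lemma \ref{key3} are used in the same way.

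\begin{lemma}\label{cartan}
We have $g_i=(k_i^2-1)/(\up_i^2-1)$. The classes of $\cE_h^{(a)}$, $\cF_h^{(a)}$ and $\cG_i^{(a)}$ are
$$\frac{e_h^a}{\prod_{j=1}^a\qi j},\qquad\frac{f_h^a}{\prod_{j=1}^a\qi j},\qquad\prod_{j=1}^a\frac{k_i^2\up_i^{2-2j}-1}{\up_i^{2j}-1},$$
where $\qi j$ is evaluated at $\up_h^2$.
\end{lemma}
\begin{proof}
By definition, $\cG_i\{1\}\oplus\one\cong\cG_i\oplus\cK_i^2$. By Lemma \ref{bigon}, $\cE_h^{(a)}\cE_h\cong\qi{a+1}\cdot\cE_h^{(a+1)}$ for $h\neq m$, and similarly for $\cF_h$. The corresponding identity of Gaussian polynomials gives
$$\cG_i^{(a)}\cG_i\cong\qi a\cdot\cG_i^{(a)}\ \oplus\ t^a\qi{a+1}\cdot\cG_i^{(a+1)}.$$
The formulas follow by induction on $a$.
\end{proof}

\begin{lemma}\label{commutator}
In $\bfK(\cU)$ we have
$$e_hf_h-f_he_h=\frac{k_h^2-k_{h+1}^2}{\up_h^2-1}\quad(h\ne m),\qquad e_mf_m+zf_me_m=z(k_m^2-k_{m+1}^2).$$
\end{lemma}
\begin{proof}
Let $N$ be a kernel on two thin parts of colours $\hat h$ and $\widehat{h+1}$. Define $\Gamma(N)\in\cC$ as follows. Split a thin part off the right of the part $h$ and another off the left of the part $h+1$, apply $N$ to them, and merge each back. The functor $\Gamma$ is exact, and $\Gamma(\one)\cong\cG_h\cG_{h+1}$. We write $\gamma(N)$ for the class of $\Gamma(N)$ when $\Gamma(N)\in\cU$.

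Let $h\ne m$, and let $\bb=\bb_{\hat h}$. In $\cE_h\cF_h$, a thin part is merged into the part $h+1$ and then split off again. In $\cF_h\cE_h$, the same happens to the part $h$. So Lemma \ref{key1} gives triangles
$$\cE_h\cF_h\to\Gamma(\bb)\oplus\cG_h\to\Gamma(\one)\to,\qquad\cF_h\cE_h\to\Gamma(\bb)\oplus\cG_{h+1}\to\Gamma(\one)\to.$$
Hence $\Gamma(\bb)\in\cU$ and $e_hf_h-f_he_h=g_h-g_{h+1}$. This is the first formula.

Let $h=m$, and put
$$N=(\dn\boxtimes\one)\,\bb_1\,(\uu\boxtimes\one),\qquad N'=(\one\boxtimes\uu)\,\bb_0\,(\one\boxtimes\dn).$$
We have the same two triangles, with $\Gamma(N)$ and $\Gamma(N')$ in place of $\Gamma(\bb)$. The terms $\cG_m$, $\cG_{m+1}$ and $\Gamma(\one)$ now carry an extra $\dn\uu$ or $\uu\dn$ on one thin part. By Lemma \ref{key3}(1), these terms lie in $\cU$, and their classes are multiplied by $1-z$. Therefore $\Gamma(N),\Gamma(N')\in\cU$, and
\begin{equation}\label{ef}
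\begin{aligned}
e_mf_m&=\gamma(N)+(1-z)\big(g_m-\gamma(\one)\big),\\
f_me_m&=\gamma(N')+(1-z)\big(g_{m+1}-\gamma(\one)\big).
\end{aligned}
\end{equation}
Compose the first filtration of Lemma \ref{key3}(3) with $\one\boxtimes\uu$ on the left and with $\uu\boxtimes\one$ on the right. The kernels $\dn_2\bb_1$, $\bb_0\dn_2$ and $\dn_2$ become
$$(\one\boxtimes\uu\dn)N,\qquad N'(\dn\uu\boxtimes\one),\qquad\dn\uu\boxtimes\uu\dn.$$
By Lemma \ref{key3}(1), their images under $\Gamma$ lie in $\cU$, and we get
$$(1-z)\big(\gamma(N)+z\gamma(N')\big)=(1+z)(1-z)^2\gamma(\one).$$
Divide by $1-z$ and substitute in \eqref{ef}. This gives $e_mf_m+zf_me_m=(1-z)(g_m+zg_{m+1})$. By Lemma \ref{cartan}, the right-hand side is $z(k_m^2-k_{m+1}^2)$.
\end{proof}

\begin{theorem}\label{relations}
There is an algebra homomorphism $\eta:\bfU\to\bfK(\cU)$ with
$$K_i\mapsto k_i,\qquad E_h\mapsto e_hk_h^{-1},\qquad F_h\mapsto(1-z)^{-\delta_{h,m}}f_hk_{h+1}^{-1}.$$
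\end{theorem}
\begin{proof}
In this proof, $E_h$ and $F_h$ denote the proposed images.

\smallskip\noindent(QS1), (QS2). The objects $\cK_i$ commute and are invertible. Moving $\cK_i$ past $\cE_h$ or $\cF_h$ produces the shift $\sigma_{\hat i}^{c}$, where $c$ is the change in $\la_i$. This shift multiplies classes by $\up_i^c$.

\smallskip\noindent(QS3). By (QS2),
$$(e_hk_h^{-1})(f_hk_{h+1}^{-1})=\up_he_hf_hk_h^{-1}k_{h+1}^{-1},\qquad(f_hk_{h+1}^{-1})(e_hk_h^{-1})=\up_{h+1}f_he_hk_h^{-1}k_{h+1}^{-1}.$$
So the case $h=k$ follows from Lemma \ref{commutator}. For $h=m$, note that $\up_m=\up$, $\up_{m+1}=\up z$ and $\up z/(1-z)=1/(\up-\up^{-1})$.

If $h\ne k$, then $\cE_h\cF_k\cong\cF_k\cE_h$. Indeed, either the two kernels act on disjoint parts, or they both split from their common part, or they both merge into it. In the last two cases we use Lemma \ref{bigon}. Moving the factors $k_i^{-1}$ to the right gives the same scalar in $E_hF_k$ and in $F_kE_h$.

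\smallskip\noindent(QS4). The two kernels act on disjoint parts.

\smallskip
For the remaining relations we need one more observation. Take a monomial in the $E_h$, or a monomial in the $F_h$. Let $j_i$ be the number of pairs of its factors in which the one applied first splits from the part $i$ and the other merges into that part. Moving all $k_i^{-1}$ to the right shows that
\begin{equation}\label{normal}
\text{the monomial}=\Big(\prod_i\up_i^{j_i}\Big)\cdot(\text{the same monomial in the }e_h\text{ or }f_h)\cdot c,
\end{equation}
where $c$ does not depend on the order of the factors.

\smallskip\noindent(QS5). Let $i$ be the part on which both $Y_h$ and $Y_k$ act. On this part, the three monomials perform the kernels $\sA_0,\sA_1,\sA_2$ of Lemma \ref{key2}, and $Y_hY_kY_h$ performs $\sA_1$. Let $y_0,y_1,y_2$ be the corresponding monomials in the $e$'s or $f$'s. Since $h\ne m$, the two parallel thin parts have their other ends on a single part of the same colour. By Lemma \ref{bigon}, inserting $\bb_{\hat i}$ on them multiplies the kernel by $\qi2$. So Lemma \ref{key2} gives
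$$(1+\up_i^2)y_1=y_0+\up_i^2y_2.$$
By \eqref{normal}, the three monomials in (QS5) are $\up_i^jy_jc$, and the relation follows.

\smallskip\noindent(QS6). By Lemmas \ref{bigon} and \ref{key3}(2), $\cE_m^2=0$ and $\cF_m^2=0$.

In each of the five quartic monomials, two thin parts pass between the parts $m$ and $m+1$, with $\dn_2$ or $\uu_2$ applied to them. Let $y_{jk}$ be the monomial in the $e$'s or $f$'s which performs $\sA_j$ on the part $m$ and $\sA_k$ on the part $m+1$. The left-hand side of (QS6) corresponds to $y_{10},y_{12},y_{01},y_{21}$, and the right-hand side to $y_{11}$.

In the kernel of $y_{11}$, insert $\bb_0$ on the two thin parts while they have colour $0$, or insert $\bb_1$ while they have colour $1$. By Lemma \ref{key2}, both resulting objects lie in $\cU$. Their classes are $y_{01}+z^{-1}y_{21}$ and $y_{10}+zy_{12}$, respectively. Lemma \ref{key3}(3) now gives
$$(y_{10}+zy_{12})+z(y_{01}+z^{-1}y_{21})=(1+z)y_{11}.$$
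Multiplying by $\up$, we obtain
$$\up y_{10}+\up^{-1}y_{12}+\up^{-1}y_{01}+\up y_{21}=(\up+\up^{-1})y_{11}.$$
By \eqref{normal}, the monomial of (QS6) corresponding to $y_{jk}$ is $\up^{j-k}y_{jk}c$. So this is the required relation.
\end{proof}

\section{Categorification of the quantum general linear supergroups}

It remains to show that $\eta$ is bijective. For this we let $\cU$ act on
$$\mathcal V_r=\bigoplus_{\la\in\Lambda(m|n,r)}D^b\Coh^\TT(X_\la),$$
each kernel acting by its integral transform.

\begin{proposition}\label{tensor}
Through $\eta$, the space $\bfK(\mathcal V_r)$ is a $\bfU$-module isomorphic to the tensor superspace $V(m|n)^{\otimes r}$.
\end{proposition}
\begin{proof}
Since $X_\la$ is a vector bundle over $\Fl_\la$, the summand indexed by $\la$ has dimension $r!/\prod_i\la_i!$. The element $k_i$ acts on it by $\up_i^{\la_i}$. Now apply Lemma \ref{known}(2).
\end{proof}

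Let $\bfU_\cZ$ be the $\cZ$-subalgebra of $\bfU$ generated by the following elements:
$$K_i^{\pm1},\qquad\prod_{j=1}^a\frac{K_i\up_i^{1-j}-K_i^{-1}\up_i^{j-1}}{\up_i^j-\up_i^{-j}},\qquad E_h^{(a)},\ F_h^{(a)}\ (h\ne m),\qquad E_m,\qquad(\up-\up^{-1})F_m.$$
Here $E_h^{(a)}$ and $F_h^{(a)}$ are the usual divided powers. Thus $\bfU_\cZ$ has the generators of the Lusztig form, with $F_m$ rescaled.

\begin{theorem}\label{main}
The homomorphism $\eta$ is an isomorphism
$$\bfU(\mathfrak{gl}_{m|n})\overset{\sim}{\longrightarrow}\bfK(\cU),$$
and it identifies $\bfU_\cZ$ with $K(\cU)$ modulo torsion. For every $r$, the projection $\cU\to\cS_r$ induces the quotient map $\bfU\to\bfU/I_r\cong\bfS(m|n,r)$.
\end{theorem}
\begin{proof}
The group $K(\cU)$ is spanned over $\cZ$ by the classes of products of the generating objects of $\cU$. By Lemma \ref{cartan} and (QS2), the class of each generating object is the image of the corresponding generator of $\bfU_\cZ$, up to a unit of $\cZ$ and a monomial in the $k_i$. Hence $\eta$ is surjective, and $\eta(\bfU_\cZ)$ is the image of $K(\cU)$ in $\bfK(\cU)$.

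An element of $\ker\eta$ acts as zero on every $\bfK(\mathcal V_r)$. By Proposition \ref{tensor} and Lemma \ref{known}, it lies in $\bigcap_rI_r=0$. So $\eta$ is injective.

The degree $r$ components of the generating objects lie in $\cS_r$, so we have a homomorphism $\bfU\to\bfK(\cS_r)$. It kills $I_r$, because $k_i$ maps to $\sum_\la\up_i^{\la_i}[\one_\la]$. The action on $\bfK(\mathcal V_r)$ factors through it, so its kernel is exactly $I_r$. Finally, $\bfU/I_r$ and $\bfK(\cS_r)$ have the same finite dimension, by Lemma \ref{known}(1) and Theorem \ref{schur}. Hence the homomorphism is surjective.
\end{proof}

\end{document}
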